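# The limit distribution of the maximum likelihood estimator in the additive hazards model under interval censoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Aalen's additive hazards model every covariate has its own time-varying effect. Lu, Goeman and Putter proposed to fit the model by maximum likelihood, requiring the hazard to be non-negative on the whole covariate domain. We develop the limit theory of this method for interval-censored event times, where Aalen's least squares estimator is not available. The estimator converges in distribution at rate $n^{1/3}$ if the examinations of a subject are separated in time, and at rate $(n\log n)^{1/3}$ if their joint density is positive on the diagonal. In both cases the limit is the unique solution of a cone-constrained problem driven by Brownian motion. The limit is symmetric, which gives confidence intervals without tuning parameters. In the absence of covariates we obtain, under regularity conditions, the limit law for "interval censoring, case 2" that Groeneboom conjectured in 1991.

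## 1 Introduction

Regression in survival analysis is usually formulated through the hazard rate. In the additive model of Aalen (1980, 1989) the hazard is linear in the covariates, with coefficients that are unspecified functions of time. The usual least squares fit can produce negative hazards, and it is not based on the likelihood.

Lu, Goeman and Putter (2020) therefore maximised the likelihood under the constraint that the hazard is non-negative for every covariate value in a cube. They described the resulting cone of coefficients and found the estimator for right-censored data in closed form. Its statistical properties were studied by simulation. This leaves the question of what distribution theory the constrained likelihood can support.

The question is most pressing when an event is only known to lie between two examinations, because Aalen's estimator cannot then be computed. For such data, additive models with constant effects were studied by Lin, Oakes and Ying (1998), Martinussen and Scheike (2002) and Zeng, Cai and Shen (2006). The closest work on time-varying effects is that of Boruvka and Cook (2015). They obtained a global rate for the maximum likelihood estimator in a Cox–Aalen model, and efficiency of its parametric part. We know of no limit distribution for the estimated time-varying effects, even with one examination per subject.

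The theory is incomplete even without covariates. The limit is known for one examination (Groeneboom and Wellner, 1992) and for two examinations that stay a fixed distance apart (Groeneboom, 1996). For two examinations that can be arbitrarily close, Groeneboom (1991) conjectured a limit law at rate $(n\log n)^{1/3}$; see also Groeneboom and Wellner (1992, Part II, Chapter 5). Birgé (1999) attained this rate with a histogram-type estimator. The conjecture itself is reported as open by Groeneboom and Ketelaars (2011) and by Groeneboom (2025).

In this paper we derive the limit distribution in the additive hazards model, for any fixed number of covariates and any bounded number of examinations, in both the separated and the non-separated case. The conjectured law follows as a corollary. We do not treat exactly observed event times.

There are two obstacles. The cone couples the coefficients, so the max–min formula of isotonic regression is lost. We replace it by a weighted energy inequality. In addition, close examinations couple the error at one time to the errors at all other times, and we have to show that these contributions cancel. The scheme of tightness, characterisation and uniqueness follows Groeneboom, Maathuis and Wellner (2008). Treating the off-diagonal terms as smooth functionals is an idea of Groeneboom (1996); see also Geskus and Groeneboom (1999). Weighted energy estimates and the hole-filling iteration (Widman, 1971) are borrowed from elliptic equations. Section 4 states the results and Section 5 applies them to confidence intervals. The proofs are in the Supplemental Information.

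## 2 Notation and model definition

Let $x=(1,x_1,\dots,x_p)^\top$, with $p\ge0$ random covariates in $[0,1]$, and scale the study period to $[0,1]$. On this period the event time $T^*$ has hazard and survival function
$$h(t\mid x)=x^\top\beta(t),\qquad S(t\mid x)=e^{-x^\top B(t)},\qquad B(t)=\int_0^t\beta(s)\,ds .$$
The non-negativity constraint says that the increments of $B$ lie in the cone
$$K=\{b:\ x^\top b\ge0\text{ for all }x\in\{1\}\times[0,1]^p\}.$$
We call such a function *$K$-increasing*. The cone is generated by the vectors $b_k$ for which $x^\top b_k$ equals $x_j$ or $1-x_j$ (Lu et al., 2020), or by $b_1=1$ if $p=0$. Its dual $K^*=\{y:y^\top b\ge0\text{ for all }b\in K\}$ contains every $x$.

A subject is examined at times $0<U_1<\dots<U_J<1$. Their number $J\geq 1$ and their values are independent of $T^*$ given $x$. We observe $x$, the examination times, and whether the event has occurred at each of them, for $n$ independent and identically distributed subjects.

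Let $g_0(v\mid x)$ be the density of $U_1$. Let $g(u,v\mid x)$ be the density of the expected number of pairs $(U_{j-1},U_j)$, $j\ge2$. We assume the following.

* **(A)** $\beta$ is Lipschitz on $[0,1]$ and takes values in the interior of $K$.
* **(B)** $\mathbb E\,xx^\top$ is non-singular. Each covariate takes finitely many values or has a bounded density.
* **(C)** $J$ is bounded. Uniformly in $x$, the functions $g_0$ and $g$ are bounded and Lipschitz on $[0,1]$ and $\{0\le u\le v\le1\}$, and the examination intensity $g_0(t\mid x)+\int_0^tg(u,t\mid x)\,du$ is bounded away from zero.

Fix $t_0\in(0,1)$. In the *separated case*, $g(u,v\mid x)=0$ whenever $v-u$ is smaller than some positive constant. This includes current status data, where $J=1$. In the *non-separated case*, $g(t_0,t_0\mid x)>0$ for all $x$. An example is given by the order statistics of two or more independent uniform times.

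## 3 Groeneboom's approximation

Write $z=x^\top\{B(v)-B(u)\}$ and define, for $u<v$,
$$\kappa(u,v)=\kappa(v,u)=\mathbb E\,\frac{xx^\top S(u\mid x)\,g(u,v\mid x)}{e^z-1},\qquad \kappa_0(v)=\mathbb E\,\frac{xx^\top g_0(v\mid x)}{e^{x^\top B(v)}-1}.$$
By (A) and (C), the matrices $\Gamma(u,v)=|v-u|\,\kappa(u,v)$ and $\Gamma_0(v)=v\,\kappa_0(v)$ are bounded and Lipschitz.

Let $\mu$ be Lebesgue measure on $\{0<u<v<1\}$ plus Lebesgue measure on the segment $\{u=0\}$. On that segment we read $\kappa$ as $\kappa_0$. The Fisher information for perturbations of $B$ that vanish at $0$ is
$$\mathcal E(f_1,f_2)=\int\{f_1(v)-f_1(u)\}^\top\kappa\,\{f_2(v)-f_2(u)\}\,d\mu .$$

Groeneboom's working hypothesis is that the terms linking different times can be ignored locally. In the non-separated case the remaining information diverges logarithmically. Cutting it off at $|v-u|\approx n^{-1/3}$ suggests the following normalisation:
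$$\begin{array}{lll}\text{separated:}&a_n=1,&\Sigma=\kappa_0(t_0)+\int_0^1\kappa(t_0,v)\,dv,\\[2mm]\text{non-separated:}&a_n=\log n,&\Sigma=\tfrac23\Gamma(t_0,t_0)=\tfrac23\,\mathbb E\,\dfrac{xx^\top S(t_0\mid x)\,g(t_0,t_0\mid x)}{x^\top\beta(t_0)}.\end{array}\tag{1}$$
In both cases $\Sigma$ is positive definite. We put $\gamma_n=(na_n)^{-1/3}$. The working hypothesis is not assumed in what follows.

## 4 Maximum likelihood estimation

### 4.1 The shape of the likelihood

Put $U_0=0$. An unindexed sum $\sum$ runs over all subjects and all their intervals $(u,v]=(U_{j-1},U_j]$ with $T^*>u$. For each such interval let $\delta=1(T^*\le v)$. The log-likelihood of a candidate $B$ is the concave function
$$\ell(B)=\sum\{\delta\log(1-e^{-z})-(1-\delta)z\}.$$

We maximise over $B=\sum_k\alpha_kb_k$, where the $\alpha_k$ are non-decreasing right-continuous step functions that start at $0$ and jump only at examination times. We allow $\alpha_k=\infty$, with $0\cdot\infty=0$, so that a survival curve may reach zero. Let $\hat B$ be any measurable choice of maximiser, let $\hat z$ be the corresponding value of $z$, and put $D=\hat B-B$.

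The intervals overlap, so the problem does not separate over time points as it does for right-censored data. With $q(z)=1/(1-e^{-z})$, define
$$\hat R(t)=\frac1n\sum x\,\{1-\delta q(\hat z)\}\,1(u<t\le v).$$

**Proposition 1.** *A maximiser exists. It satisfies $\hat R(t)\in K^*$ for all $t$, and $\hat R^\top d\hat B=0$ wherever $\hat B$ is finite.*

### 4.2 Global behaviour

The symbol $\lesssim$ hides constants that depend only on the distribution of the data and on $t_0$. Let $\tau_n=1-n^{-1/2}$ and $\bar\epsilon=n^{-1/3}\log n$.

**Lemma 1.** *With probability tending to one, $\hat B$ is finite on $[0,\tau_n]$, and*
$$|D(t)|\lesssim\bar\epsilon^{\,2/3}+\bar\epsilon\,(1-t)^{-1/2}\quad(t\le\tau_n),\qquad\int_{n^{-1/5}}^{\tau_n}|D(t)|^2\,\frac{dt}t\lesssim\bar\epsilon^{\,2}.$$

Averages of the error are smaller than $n^{-1/3}$ by a power of $n$.

**Lemma 2.** *There is $\sigma\in(0,10^{-3}]$ such that, with probability tending to one,*
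$$\sup_{t\le\tau_n}\Big|\int_0^tD(s)\,ds\Big|\lesssim n^{-1/3-2\sigma}.$$

### 4.3 Local behaviour

Close examinations lead to a uniform rate without a logarithmic factor.

**Lemma 3.** *In the non-separated case there is a neighbourhood of $t_0$ on which $\sup|D|\lesssim n^{-1/3}$, with probability tending to one.*

The limit is described by a continuous version of Proposition 1. Call a triple of processes $(G,R,W)$ on $\mathbb R$ a *solution* if:

* $W$ is a two-sided Brownian motion with covariance matrix $\Sigma$ per unit time;
* $G$ is right-continuous and $K$-increasing;
* the family $\{R(y):y\in\mathbb R\}$ is bounded in probability;
* almost surely, for all $y$,
$$R(y)=R(0)+W(y)-\Sigma\int_0^y\{G(s)-\beta(t_0)s\}\,ds\ \in K^*,\qquad R^\top dG=0.\tag{2}$$

**Lemma 4.** *A solution exists, and the law of $G$ is unique. The process $G(y)-\beta(t_0)y$ is stationary, and $G(0)$ has the same law as $-G(0)$. The variable $c^\top G(0)$ is non-degenerate for every $c\ne0$, and it has no atoms if $c^\top\beta(t_0)\ne0$.*

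We can now state the main result.

**Theorem 1.** *Assume (A)–(C). In both the separated and the non-separated case, the finite-dimensional distributions of $\gamma_n^{-1}\{\hat B(t_0+\gamma_ny)-B(t_0)\}$ converge to those of $G(y)$. In particular, with $\Sigma$ given by (1),*
$$n^{1/3}\{\hat B(t_0)-B(t_0)\}\xrightarrow{d}G(0)\quad\text{in the separated case},$$
$$(n\log n)^{1/3}\{\hat B(t_0)-B(t_0)\}\xrightarrow{d}G(0)\quad\text{in the non-separated case}.$$

The estimator is the same in both cases, so it adapts to the examination scheme. The limit depends on the model only through $K$, $\beta(t_0)$ and $\Sigma$.

### 4.4 Example

Take $p=0$. Then $\hat F=1-e^{-\hat B}$ is the classical non-parametric maximum likelihood estimator of the distribution function $F$ of $T^*$. Let $\mathbb Z$ be the location of the minimum of standard two-sided Brownian motion plus $y^2$.

**Corollary 1.** *Let $F(0)=0$ and $F(1)\le1$, and let $F$ have a strictly positive Lipschitz density $f$ on $[0,1]$. Assume (C) and $g(t_0,t_0)>0$. Then*
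$$(n\log n)^{1/3}\,\frac{\hat F(t_0)-F(t_0)}{\{\frac34f(t_0)^2/g(t_0,t_0)\}^{1/3}}\xrightarrow{d}2\mathbb Z .$$

For $J=2$, $g$ is the joint density of the two examination times, and this is the conjectured limit. Our conditions on $f$ and $g$ are global, and we do not claim the result under conditions at $t_0$ alone. They cover the standard example of a uniform event time with two independent uniform examinations.

## 5 Application

Split the sample into $m$ groups of nearly equal size, with $m$ fixed, and compute $\hat S(t_0\mid x)=\exp\{-x^\top\hat B(t_0)\}$ in each group. Since $x^\top\beta(t_0)>0$, Theorem 1 and Lemma 4 show that each estimate falls on either side of the truth with probability tending to $1/2$. The range of the $m$ independent estimates therefore covers $S(t_0\mid x)$ with probability tending to $1-2^{1-m}$. For $m=6$ this is $96.9\%$.

This is the construction of Kuchibhotla, Balakrishnan and Wasserman (2024). It requires no estimate of $\beta$ or $\Sigma$, and no knowledge of which of the two rates applies. It also applies to a cumulative effect $B_j(t_0)$ whenever $\beta_j(t_0)\ne0$.

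## Supplemental Information

Throughout, $n$ is large, $\epsilon=n^{-1/3}$, $\Lambda=\log\log n$ and $\rho_1=n^{-1/1000}$.

### S1 Preliminaries and proof of Proposition 1

The likelihood is continuous on the compact set of ordered values of the $\alpha_k$ in $[0,\infty]$, and its maximum is positive. Adding a small multiple of $b1_{[t,1]}$, with $b\in K$, changes $\ell$ at rate $-nb^\top\hat R(t)$. Hence $\hat R(t)\in K^*$. An existing finite jump can be both enlarged and reduced, which gives $\hat R^\top d\hat B=0$. ∎

By (A), $z\asymp v-u$, and there is $c_0>0$ with
$$y^\top\beta(t)\ge c_0|y|\qquad(y\in K^*,\ 0\le t\le1).\tag{3}$$
The vertices $x$ of the covariate domain span $\mathbb R^{p+1}$. For each vertex, $x^\top\hat B$ is non-decreasing and non-negative, and $x^\top B$ is Lipschitz. This gives the first two of the following facts.

* **(M1)** The variation of $\hat B$ and of $D$ on $(t,t']$ is $\lesssim t'-t+|D(t)|+|D(t')|$.
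* **(M2)** There is $c>0$ such that $|D(t)|\ge h$ implies $|D|\ge ch$ either on $[t-ch,t]\subset[0,1]$ or on $[t,t+ch]\cap[0,1]$.
* **(M3)** If $R$ takes values in $K^*$, and $|D|\le c_0s/4$ at $t$ and at $t+s$, then
$$|R(t)|\lesssim\sup_{(t,t+s]}|R-R(t)|+\frac1s\int_{(t,t+s]}R^\top d\hat B .$$

For (M3), note that $R(t)^\top\{\hat B(t+s)-\hat B(t)\}\ge c_0s|R(t)|/2$ by (3), and use (M1).

### S2 Proof of Lemma 1

Let $\pi$ denote the conditional probability of the observed outcome under a candidate parameter, and $\pi_0$ its true value. We use the following case of van de Geer (2000, Theorem 7.4). If the functions $\{(\pi+\pi_0)/2\}^{1/2}$ have $L^2$ bracketing entropy $\lesssim\eta^{-1}\log^2(1/\eta)$ at small scales $\eta$, then the Hellinger error of the maximum likelihood estimator is $\lesssim\bar\epsilon$ with probability tending to one.

To verify the entropy bound, write a candidate survival function as $\prod_k\exp(-\alpha_kx^\top b_k)$. By (B), truncating each $\alpha_k$ at $\eta^{-8}$ changes it by at most a fixed function of $x$ with $L^2$ norm $\lesssim\eta^4$. The product is Lipschitz in the functions $\log(1+\alpha_k)$. After truncation these are monotone and $\lesssim\log(1/\eta)$.

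Monotone functions into $[0,1]$ have bracketing entropy $\lesssim1/\eta$ under every probability measure (van der Vaart and Wellner, 1996, Theorem 2.7.5). We apply this to the measure $dt/(t+\eta^4)$, whose mass is $\lesssim\log(1/\eta)$. The result is a set of brackets for the survival function of size $\lesssim\eta$, with log-cardinality $\lesssim\eta^{-1}\log^{3/2}(1/\eta)$.

A bracket of width $w$ for $\pi$ gives one of squared width $\lesssim\min(1,w^2/\pi_0)$ for $\{(\pi+\pi_0)/2\}^{1/2}$. We have $\pi_0\gtrsim v-u$ for an event in $(u,v]$, and $\pi_0\gtrsim1$ for survival past $U_J$. Intervals shorter than $\eta^4$ occur with probability $\lesssim\eta^4$. The new brackets therefore have size $\lesssim\eta\log^{1/2}(1/\eta)$, which proves the entropy bound.

Merging outcomes decreases the Hellinger distance. With $F=1-S$, condition (C) therefore gives
$$\int_0^1\mathbb E_x\{\hat F(t\mid x)^{1/2}-F(t\mid x)^{1/2}\}^2dt\lesssim\bar\epsilon^{\,2}.$$
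Put $d=\min(|D|,1)$, with $d=1$ where $\hat B$ is infinite. By (B), $\mathbb E_x(\hat F-F)^2\gtrsim d^2$, while $\hat F+F\lesssim t+d$. Thus
$$\int_0^1\frac{d(t)^2}{t+d(t)}\,dt\lesssim\bar\epsilon^{\,2}.$$
By (M2), $d(t)^2\min\{d(t),1-t\}\lesssim\bar\epsilon^{\,2}$. This is the first assertion. It shows that $d=|D|\lesssim t$ on $[n^{-1/5},\tau_n]$, and the second assertion follows. ∎

From now on we work on the event of Lemma 1 and set $D=0$ on $(\tau_n,1]$. In particular, $|D|\le n^{-1/5}$ on $[0,1-\rho_1/2]$.

### S3 Linearisation of the score

Let $\mathcal M=\{2^{-k}n^{-1/5}:k\ge0\}\cap[\epsilon,\infty)$. For $M\in\mathcal M$ put $r=C_0M$. The constant $C_0\ge\max(1,4/c_0)$ is chosen so large that $\hat z\ge z/2$ whenever $v\le\tau_n$, $v-u>r$ and $|D(u)|,|D(v)|\le M$.

Call an interval *short* if $v-u\le r$, *medium* if $r<v-u\le r\log n$, and *long* otherwise. The score cannot be linearised on short intervals, but their non-linear terms have a favourable sign, so we remove them. Define
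$$\hat R_r(t)=\hat R(t)+\frac1n\sum_{\rm short}x\,\delta q(\hat z)\,1(u<t\le v),$$
$$W_r(t)=\frac1n\sum_{v-u>r}x\{\delta q(z)-1\}\,1(u<t\le v).$$
For intervals $I\subset[\rho_1,1-\rho_1]$ define
$$\xi_r(I)=\frac1n\sum_{\rm short}\delta\,1\{(u,v]\cap I\ne\emptyset\},\qquad\zeta_r(I)=\frac1n\sum_{\rm medium}\frac{\delta\,1(u\in I\text{ or }v\in I)}{(v-u)^2}.$$
Proposition 1, inequality (3) and the bound $\hat zq(\hat z)\le1+\hat z$ give
$$\hat R_r\in K^*,\qquad|\hat R_r|\lesssim\beta^\top\hat R_r\lesssim1,\qquad\int_I\hat R_r^\top d\hat B\lesssim\xi_r(I).\tag{4}$$
An interval contains the event with probability $\lesssim v-u$, so
$$\mathbb E\,\xi_r(I)\lesssim r^2(|I|+r),\qquad\mathbb E\,\zeta_r(I)\lesssim|I|\Lambda.\tag{5}$$

Divide $(0,\tau_n]$ into cells of length $\asymp\epsilon$, and add the cell $\{0\}$ and the *last* cell $(\tau_n,1]$. A *box* $Q$ is a product of two cells, and $s_Q$ is the supremum of $v-u$ on it. We only use boxes that contain long intervals. If the last cell is involved, we also require $s_Q\ge\rho_1$.

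With probability tending to one, the following bounds hold for all $M\in\mathcal M$, all $t$ and $I$ in $[\rho_1,1-\rho_1]$, and all such boxes:
$$\frac1n\sum_{\rm short}1(u<t\le v)\lesssim r^2,\qquad|W_r(t)|\lesssim\frac{\log n}{\sqrt n},\qquad\frac1n\sum_{(u,v)\in Q}\delta\lesssim\mu(Q)s_Q,\tag{6}$$
$$\xi_r(I)\lesssim r^2(|I|+r)+\frac{\log n}n,\qquad\zeta_r(I)\lesssim|I|\Lambda+\frac{\log n}{nr^2}.\tag{7}$$
On the same event, for $t,t'$ in a fixed compact subinterval of $(0,1)$,
$$|W_r(t')-W_r(t)|\lesssim\Big\{\sqrt{\frac{|t'-t|}n}+\frac1{nr}\Big\}\log n.\tag{8}$$
Finally, if $Q$ does not involve the last cell and $Q'$ is the set of long intervals in a subrectangle of $Q$, then
$$\Big|\frac1n\sum_{(u,v)\in Q'}\delta|q'(z)|\,xx^\top-\int_{Q'}\kappa\,d\mu\Big|\lesssim\mu(Q)\,(\epsilon\log n)^{1/2}s_Q^{-3/2}.\tag{9}$$

Each bound follows from Bernstein's inequality over subjects. The summands of $W_r$ are centred and $\lesssim1/r$. Their variances are $\lesssim\log n$ in (6) and $\lesssim|t'-t|\log n$ in (8). In (9) the summands are $\lesssim s_Q^{-2}$ with variance $\lesssim\mu(Q)s_Q^{-3}$, and we have $n\mu(Q)\gtrsim1/\epsilon$ and $s_Q\ge\epsilon\log n$.

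For uniformity, take a union bound over endpoints in a grid of mesh $n^{-4}$. With probability tending to one, no grid interval contains examinations of two subjects. Rounding the endpoints then changes the terms of only a bounded number of subjects. We work on this event from now on.

Define
$$\mathcal LD(t)=\int_{u<t\le v}\kappa\,\{D(v)-D(u)\}\,d\mu,\qquad E_r=\hat R_r-\mathcal LD+W_r .$$

**Lemma S1.** *Let $I=[t,t')\subset[2\rho_1,1-2\rho_1]$, and suppose that $|D|\le M\in\mathcal M$ within distance $\rho_1$ of $I$.*

1. *If $M=n^{-1/5}$, then $|E_r(t)|\lesssim n^{-0.36}$.*
2. *In general, $|E_r(t')-E_r(t)|\lesssim M(|I|+M)\Lambda+M\zeta_r(I)$.*
3. *In the separated case, $|E_r(t')-E_r(t)|\lesssim n^{-0.36}(|I|+\epsilon)$.*

*Proof.* Short intervals contribute $O(M^2)$ to $\hat R_r$, by (6), and also to $\mathcal LD$. On the other intervals we compare
$$\frac1n\sum x\,\delta\{q(z)-q(\hat z)\}\quad\text{with}\quad\int\kappa\,\{D(v)-D(u)\}\,d\mu .$$
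Both carry the factor $1(u<t\le v)$ in part 1, and the factor $1_I(v)-1_I(u)$ in parts 2 and 3. All intervals involved have $\hat z\ge z/2$. This holds by the choice of $C_0$ if $v-u\le\rho_1$, and by Lemma 1 and monotonicity otherwise. We use $|q'(z)|\lesssim z^{-2}$ and $|q''(z)|\lesssim z^{-3}$.

*Medium intervals.* We bound the sum and the integral separately. This gives $M\zeta_r(I)+M|I|\Lambda$ in part 2. In part 1 the endpoints lie within $r\log n$ of $t$, and (7) gives $M^2\log^2n$.

*Long intervals.* Let $D_Q$ be $\epsilon$ plus the supremum of $|D|$ on the two cells of $Q$. If the last cell is not involved, expand $q$ to first order. Bound the remainder by (6). Bound the linear terms, in $D(u)$ and $D(v)$ separately, by (9), integration by parts and (M1). The error on $Q$ is then
$$\lesssim\mu(Q)\big\{D_Q^2s_Q^{-2}+D_Q(\epsilon\log n)^{1/2}s_Q^{-3/2}\big\}.\tag{10}$$
If the last cell is involved, the error is $\lesssim\mu(Q)/\rho_1$ by (6).

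On boxes with $s_Q\le\rho_1/2$ we have $D_Q\lesssim M$. Their total contribution in part 2 is
$$\lesssim(|I|+\epsilon)\int_{r\log n}^1\{M^2s^{-2}+M(\epsilon\log n)^{1/2}s^{-3/2}\}\,ds\lesssim M(|I|+\epsilon).$$
In part 1 the factor $|I|+\epsilon$ is replaced by $s$ inside the integral. This gives $M^2\log n+M(\epsilon\log n)^{1/2}\lesssim n^{-0.36}$.

For the remaining boxes, Lemma 1 shows that the sum over all cells of length times $\sup|D|^2$ is $\lesssim n^{-2/5}$. Their total contribution in part 1 is therefore
$$\lesssim\rho_1^{-2}\{n^{-2/5}+n^{-1/5}(\epsilon\log n)^{1/2}+n^{-1/2}\}\lesssim n^{-0.36}.$$
In parts 2 and 3 one cell must meet $I$, which gives an extra factor $|I|+\epsilon$. In the separated case only these boxes occur. ∎

### S4 Proof of Lemma 2

*Step 1: an approximate score equation.* Take $M=n^{-1/5}$. On subintervals of $[2\rho_1,1-2\rho_1]$ of length $r$, the oscillation of $\mathcal LD$ is $\lesssim Mr/\rho_1$. By Lemma S1 and (6), that of $\hat R_r$ is $\lesssim n^{-0.36}$. Now (M3), (4) and (7) give $|\hat R_r|\lesssim n^{-0.36}$. Hence $|\mathcal LD|\lesssim n^{-0.36}$ on $[3\rho_1,1-3\rho_1]$.

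The same bound holds for $D^\circ=D1_{[n^{-1/5},1]}$, because $\int|D-D^\circ|\le n^{-2/5}$.

Let $H=L^2((0,1],du/u;\mathbb R^{p+1})$, with norm $\|\cdot\|$, so that $\|D^\circ\|\lesssim\bar\epsilon$. Let $V_j\subset H$ consist of the functions that are constant on the dyadic intervals of length $2^{-j}$ and vanish on the first of them. Let $P_j$ be the orthogonal projection on $V_j$. Then $V_0=\{0\}$, the spaces increase, and their union is dense.

Let $j_n$ be the largest $j$ with $2^{-j}\ge3\rho_1$. For $f\in V_j$, the form $\mathcal E(D^\circ,f)$ is the sum of $\Delta f(t)^\top\mathcal LD^\circ(t)$ over the jumps of $f$, whose total size is at most $2^{j+1}\|f\|$. Therefore
$$|\mathcal E(D^\circ,f)|\lesssim n^{-0.35}\|f\|\qquad(f\in V_j,\ j\le j_n).\tag{11}$$

*Step 2: two properties of the information.* For $f\in V_j$, the Cauchy–Schwarz inequality, (B) and (C) give
$$\mathcal E(f,f)\gtrsim\mathbb E\sum_{i=1}^J\frac{[x^\top\{f(U_i)-f(U_{i-1})\}]^2}{U_i-U_{i-1}}\ge\mathbb E\max_i\frac{\{x^\top f(U_i)\}^2}{U_i}\gtrsim\|f\|^2.\tag{12}$$
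Moreover, $\mathcal E(\cdot,f)=\langle\cdot,\mathcal If\rangle_H$, where
$$\mathcal If(u)=\Gamma_0(u)f(u)+u\,\psi(u),\qquad\psi(u)=\int_0^1\kappa(u,v)\{f(u)-f(v)\}\,dv .$$
We claim that
$$\|(1-P_k)\mathcal If\|\lesssim2^{-(k-j)/2}\|f\|\qquad(k\ge j).\tag{13}$$

The term $\Gamma_0f$ lies within $O(2^{-k})\|f\|$ of $V_k$, because $\Gamma_0$ is Lipschitz.

For the other term, let $f_i$ be the value of $f$ on the $i$th interval of level $j$, and put $\tilde f_i=\sum_l|f_l|(1+|i-l|)^{-2}$. For $u$ in the $i$th interval, let $e(u)$ be the distance to its nearer endpoint. Since $|\partial_u\kappa|\lesssim(u-v)^{-2}$, we have $|\psi'(u)|\lesssim\tilde f_i/e(u)$.

Let $\bar\psi$ be obtained by averaging $\psi$ over the intervals of level $k$. The $m$th such interval from an endpoint contributes $\lesssim2^{-k}\tilde f_i^{\,2}/m^2$ to $\int|\psi-\bar\psi|^2du$. This also holds for $m=1$, since the singularity is at most logarithmic. Summing, and applying Young's convolution inequality,
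$$\int|\psi-\bar\psi|^2du\lesssim2^{-k}\sum_i|f_i|^2\le2^{-(k-j)}\|f\|^2.$$
Young's inequality and $|\kappa|\lesssim|u-v|^{-1}$ also give $\int|\psi|^2du\lesssim(1+j)^2\|f\|^2$.

Let $\underline u$ be the left endpoint of the interval of level $k$ that contains $u$. Then $\underline u\bar\psi\in V_k$, and
$$\|u\psi-\underline u\bar\psi\|^2\lesssim\int|\psi-\bar\psi|^2du+2^{-k}\int|\psi|^2du .$$
This proves (13).

*Step 3: iteration.* Put $d_k=\|(P_{k+1}-P_k)D^\circ\|$ and $f=P_jD^\circ$. We have $\mathcal E(f,f)=\mathcal E(D^\circ,f)-\langle D^\circ-f,\mathcal If\rangle_H$. By (11)–(13) and Cauchy–Schwarz,
$$\sum_{k<j}d_k^2=\|f\|^2\lesssim n^{-0.7}+\sum_{k\ge j}2^{-(k-j)/2}d_k^2\qquad(1\le j\le j_n).$$

Let $\Psi_j=\sum_k\min\{1,2^{-(k-j)/2}\}d_k^2$. The last sum in the display is a fixed multiple of $\Psi_j-\Psi_{j-1}$, so $\Psi_j\lesssim n^{-0.7}+\Psi_j-\Psi_{j-1}$. Equivalently, $\Psi_{j-1}\le\vartheta\Psi_j+n^{-0.7}$ for a constant $\vartheta<1$. Since $\Psi_{j_n}\lesssim\bar\epsilon^{\,2}$,
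$$\|P_jD^\circ\|^2\le\Psi_j\lesssim\vartheta^{\,j_n-j}\bar\epsilon^{\,2}+n^{-0.7}.$$

For a unit vector $c$, the function $cu1_{[0,t]}(u)$ has norm at most one and lies within $O(2^{-j/2})$ of $V_j$. Hence
$$\Big|\int_0^tD^\circ\Big|\lesssim\|P_jD^\circ\|+2^{-j/2}\bar\epsilon .$$
Take $j=\lfloor j_n/2\rfloor$. Since $j_n\asymp\log n$, this gains a power of $n$ over $n^{-1/3}$. ∎

Put $\rho=n^{-\sigma}\ge\rho_1$. Integration by parts now gives, for every interval $I$ at distance at least $\rho$ from $u$,
$$\Big|\int_I\kappa(u,v)D(v)\,dv\Big|\lesssim n^{-1/3-\sigma}.\tag{14}$$

### S5 The non-local term

Define
$$A(u)=\kappa_0(u)+\int_{|v-u|>r}\kappa(u,v)\,dv,\qquad\Theta(u)=\int_{|v-u|>r}\kappa(u,v)D(v)\,dv .$$
Under the assumption of Lemma S1,
$$\mathcal LD(t)-\mathcal LD(t')=\int_t^{t'}(AD-\Theta)\,du+O(M^2).\tag{15}$$
There is no remainder in the separated case.

In the non-separated case, choose a compact neighbourhood $\mathcal N\subset(0,1)$ of $t_0$ on which $\Gamma(u,u)$ is positive definite. There $A(u)=2\Gamma(u,u)\log(1/r)+O(1)$. The direct bound on $\Theta$ is $M\log n$, which is as large as the bound on $AD$. The next lemma provides the cancellation.

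**Lemma S2.** *In the non-separated case, suppose that $|D|\le M\in\mathcal M$ on $[t^*-4\rho,t^*+4\rho]\subset\mathcal N$. Then $|\Theta|\lesssim M\Lambda$ on $[t^*-\rho,t^*+\rho]$.*

*Proof.* By (14), $|AD-\Theta|\lesssim M\log n$ within $3\rho$ of $t^*$. Recall that $nM^3\ge1$. By Lemma S1, (7), (8) and (15), the oscillation of $\hat R_r$ over intervals of length $r$ in this region is $\lesssim M^2\log n$. By (M3), (4) and (7), it follows that $|\hat R_r|\lesssim M^2\log n$ within $2\rho$ of $t^*$.

Fix $t$ within $\rho$ of $t^*$, and let $I=[t-s,t+s)$ with $M\log^2n\le s\le\rho$. Using $\mathcal LD=\hat R_r+W_r-E_r$ and the same bounds, we get
$$|\mathcal LD(t-s)-\mathcal LD(t+s)|\lesssim Ms\Lambda.\tag{16}$$
The difference on the left equals
$$\int_I\Big\{\kappa_0(u)+\int_{I^c}\kappa(u,v)\,dv\Big\}D(u)\,du-\int_{I^c}\Big\{\int_I\kappa(u,v)\,du\Big\}D(v)\,dv .$$

The first bracket is $2\Gamma(t,t)\log(1/s)$ plus a remainder whose absolute integral over $I$ is $O(s)$. In the second term, the region $|v-t|>2\rho$ contributes $O(Ms)$ by (14), and the region $|v-t|<2s$ contributes $O(Ms)$ directly. In between, the second bracket equals
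$$\frac{2s\,\Gamma(t,t)}{|v-t|}+O\Big(s+\frac{s^2}{(v-t)^2}\Big).$$

Put $m(s)=(2s)^{-1}\int_ID$ and $\Phi(s)=\int_s^\rho m(y)\,dy/y$. Integration by parts gives
$$\int_{s<|v-t|<\rho}\frac{D(v)}{|v-t|}\,dv=2\Phi(s)+O(M).\tag{17}$$
Since $\Gamma(t,t)^{-1}$ is bounded on $\mathcal N$, (16) becomes
$$m(s)\log(1/s)-\Phi(s)=O(M\Lambda).$$
Equivalently,
$$\Big|\frac d{ds}\,\frac{\Phi(s)}{\log(1/s)}\Big|\lesssim\frac{M\Lambda}{s\log^2(1/s)} .$$
Integrating from $s$ to $\rho$, where $\Phi$ vanishes, gives
$$|\Phi(s)|\lesssim M\Lambda\,\frac{\log(1/s)}{\log(1/\rho)}\lesssim M\Lambda .$$

Now take $s=M\log^2n$ and split $\Theta(t)$ at distances $s$ and $\rho$ from $t$. The inner part is $\lesssim M\log(s/r)\lesssim M\Lambda$. The middle part is $\lesssim M\Lambda$ by (17), because $\kappa(t,v)=\Gamma(t,t)/|v-t|+O(1)$. The outer part is bounded by (14). ∎

For a centre $t$ near $t_0$, write $I_s=[t-s,t+s]$ and
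$$Z(u)=\hat R_r(u)-\hat R_r(t)+\int_t^uA(w)D(w)\,dw .$$
Lemmas S1 and S2, with (14) and (15), show that for $s\le\rho$,
$$\sup_{u\in I_s}|Z(u)+W_r(u)-W_r(t)|\lesssim\begin{cases}n^{-1/3-\sigma}(s+\epsilon)&\text{(separated)},\\ M(s+M)\Lambda+M\zeta_r(I_s)&\text{(non-separated)}.\end{cases}\tag{18}$$
In the first line $M=n^{-1/5}$. In the second line we require $|D|\le M$ on $I_{4\rho}\subset\mathcal N$. In both cases the eigenvalues of $A$ are of order $a_n$ near $t_0$.

### S6 A weighted energy inequality

**Lemma S3.** *Fix $\theta\in(0,c_0/6]$. Let $0<\lambda_0\le\rho$, and suppose that*
$$s\sup_{I_s}|Z|+\int_{I_s}\hat R_r^\top d\hat B\le a_n\lambda_0^{1/2}s^{5/2}\qquad(\lambda_0\le s\le\rho).\tag{19}$$
*Then, with constants that may depend on $\theta$,*
$$|D(u)|\le C\lambda_0+\theta|u-t|\quad(u\in I_\rho),\qquad|\hat R_r(t)|\le Ca_n\lambda_0^2 .$$

*Proof.* Let $\lambda$ be the smallest number not below $\lambda_0$ such that $|D(u)|\le\theta(\lambda+|u-t|)$ on $I_\rho$. Since $|D|\le n^{-1/5}=o(\rho^3)$, we have $\lambda\le\rho$. Put
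$$\varphi(u)=(1+|u-t|/\lambda)^{-3},\qquad\text{so that}\qquad|\varphi'||D|\le\tfrac12c_0\varphi .$$
All integrals below are over $(t-\rho,t+\rho]$.

The function $Y=\hat R_r-Z$ is Lipschitz, with $Y'=-AD$ and $|Y|\lesssim a_n$. By (3),
$$c_0\int\varphi|\hat R_r|\,du\le\int\varphi\hat R_r^\top dB=\int\varphi\hat R_r^\top d\hat B-\int\varphi Z^\top dD-\int\varphi Y^\top dD .$$
Integration by parts gives
$$-\int\varphi Y^\top dD=-[\varphi Y^\top D]+\int\varphi'Y^\top D\,du-\int\varphi D^\top AD\,du .$$
The boundary term is $\lesssim(\lambda/\rho)^3a_nn^{-1/5}=o(a_n\lambda^3)$. Also $|\varphi'Y^\top D|\le\frac12c_0\varphi(|\hat R_r|+|Z|)$. Therefore
$$\int\varphi|\hat R_r|\,du+a_n\int\varphi|D|^2du\lesssim\int\varphi\hat R_r^\top d\hat B+\int\varphi|Z|\,(|dD|+du)+o(a_n\lambda^3).$$

Split the range at the distances $2^k\lambda$ from $t$. On the $k$th piece $\varphi\lesssim2^{-3k}$, and the variation of $D$ is $\lesssim2^k\lambda$ by (M1). By (19), this piece contributes $\lesssim2^{-k/2}a_n\lambda_0^{1/2}\lambda^{5/2}$. Summing over $k$,
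$$\int\varphi|\hat R_r|\,du+a_n\int\varphi|D|^2du\lesssim a_n\lambda_0^{1/2}\lambda^{5/2}+o(a_n\lambda^3).\tag{20}$$

Suppose that $\lambda>\lambda_0$. Then some $u^*\in I_\rho$ satisfies $|D(u^*)|\ge h:=\theta(\lambda+|u^*-t|)/2$. Since $h\le n^{-1/5}$, the interval given by (M2) lies in $I_\rho$. It has length $ch$, and on it $|D|\gtrsim h$ and $\varphi\gtrsim(\lambda/h)^3$. Thus $\int\varphi|D|^2du\gtrsim\lambda^3$, and (20) forces $\lambda\lesssim\lambda_0$. This proves the first assertion.

Now (20) gives $\int_{I_{\lambda_0}}|\hat R_r|\,du\lesssim a_n\lambda_0^3$. By (19) and the first assertion, $|\hat R_r-\hat R_r(t)|\lesssim a_n\lambda_0^2$ on $I_{\lambda_0}$. The second assertion follows. ∎

### S7 Proof of Lemma 3

Choose $\rho_0>0$ with $[t_0-2\rho_0,t_0+2\rho_0]\subset\mathcal N$. Let $M_j$ be the smallest element of $\mathcal M$ that bounds $|D|$ within distance $\rho_0+4j\rho$ of $t_0$. The sequence $M_j$ is non-decreasing, and $\mathcal M$ has $O(\log n)$ elements. Hence $M_j=M_{j+1}=:M$ for some $j=O(\log n)$. For this $j$ we have $j\rho\to0$.

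If $M=\min\mathcal M$, we are done. Otherwise there is a centre $t$ with $|D(t)|>M/2$ and $|D|\le M$ on $I_{4\rho}\subset\mathcal N$. By (4), (7), (8) and (18), the left side of (19) is
$$\lesssim M(s+M)^2\{\Lambda+(nM^3)^{-1/2}\log n\}.$$
Take $\lambda_0=M/(2C)$, with $C$ from Lemma S3. If $nM^3$ exceeds a sufficiently large constant, then (19) holds. Lemma S3 then gives $|D(t)|\le M/2$, a contradiction. Hence $M\lesssim n^{-1/3}$. ∎

### S8 Proof of Lemma 4 and Theorem 1

We now fix a non-random $M\in\mathcal M$. In the separated case take $M=n^{-1/5}$. In the non-separated case take $M\asymp\epsilon$, large enough to exceed the bound of Lemma 3. In both cases $\gamma_n/r\to0$, and $A(u)/a_n\to\Sigma$ uniformly for $|u-t_0|\le2\rho$. Note that $a_n\gamma_n^3=1/n$.

*Step 1: the noise.* Given the covariates and examination times, a subject's terms $\delta q(z)-1$ are martingale differences with conditional variances $1/(e^z-1)$. Consider two intervals $I,I'$ near $t_0$ that lie in a common window shorter than $r$. The increments of $W_r$ over them have covariance $n^{-1}\int_{I\cap I'}A$.

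Each subject contributes a bounded number of weighted indicators of half-lines, so the uniform covering numbers are polynomial. For increments within $I_s$, the envelope has second moment $\lesssim a_ns$. The maximal inequality for such classes (van der Vaart and Wellner, 1996, Theorem 2.14.1) gives
$$\mathbb E\sup_{I_s}|W_r-W_r(t)|\lesssim(a_ns/n)^{1/2}.\tag{21}$$

After division by $a_n\gamma_n^2$, a single subject contributes at most $O(\gamma_n/r)=o(1)$. The Lindeberg central limit theorem for such classes (*ibid.*, Theorem 2.11.22) therefore shows that
$$W_n(y):=-\frac{W_r(t_0+\gamma_ny)-W_r(t_0)}{a_n\gamma_n^2}$$
converges in law to $W$, uniformly on compact sets.

*Step 2: tightness.* Let $t$ be a non-random centre within $\rho$ of $t_0$, and let $\gamma_n\le s\le\rho$. The right side of (18) has expectation $o(a_n\gamma_ns)$, uniformly in $t$ and $s$. In the non-separated case this follows from (5) and from $M^2\Lambda=o(a_n\gamma_n^2)$, since $a_n\gamma_n^2=\epsilon^2(\log n)^{1/3}$.

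In the separated case $\xi_r(I_s)=0$. In the non-separated case $\mathbb E\,\xi_r(I_s)\lesssim\epsilon^2(s+\epsilon)\lesssim a_n\gamma_ns^2$.

Together with (21), this shows that the left side of (19) is bounded, on our event, by a random variable that increases with $s$ and has mean $\lesssim a_n\gamma_ns^2$. Take $\lambda_0=L\gamma_n$ with $L\ge1$, and apply Markov's inequality at $s=\min(2^k\lambda_0,\rho)$, $k\ge0$. It follows that (19) holds with probability at least $1-O(1/L)-o(1)$. With this probability, Lemma S3 gives
$$|D(u)|\le CL\gamma_n+\theta|u-t|\quad(u\in I_\rho),\qquad|\hat R_r(t)|\le CL^2a_n\gamma_n^2.\tag{22}$$
The constants do not depend on $t$.

*Step 3: restoring the short intervals.* We claim that $\hat R_r-\hat R=o_P(a_n\gamma_n^2)$ uniformly on $I=[t_0-y\gamma_n,t_0+y\gamma_n]$, for each fixed $y>0$. In the separated case the difference is zero.

In the non-separated case put $\omega=(\log n)^{1/6}$. The expected number of intervals with $\delta=1$ and $v-u\le\omega\gamma_n$ that meet $I$ is $O(n\omega^3\gamma_n^3)=o(1)$. If $\theta$ is chosen small enough, (22) gives $\hat z\ge z/2$ for all other short intervals that meet $I$. Their total contribution is
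$$\lesssim\frac{\xi_r(I)}{\omega\gamma_n}=O_P\Big(\frac1{n\omega\gamma_n}\Big)=o_P(a_n\gamma_n^2).$$

*Step 4: passage to the limit.* Put
$$G_n(y)=\frac{\hat B(t_0+\gamma_ny)-B(t_0)}{\gamma_n},\qquad R_n(y)=\frac{\hat R(t_0+\gamma_ny)}{a_n\gamma_n^2}.$$
By (18) and Steps 2 and 3, uniformly on compact sets,
$$R_n(y)=R_n(0)+W_n(y)-\Sigma\int_0^y\{G_n(s)-\beta(t_0)s\}\,ds+o_P(1).$$

By (22) and Helly's selection theorem, $G_n$ is tight in $L^1_{\rm loc}$. The display then shows that $R_n$ is tight, with continuous limits. Along any subsequence we can extract a further one and a Skorokhod representation on which $(R_n,W_n)\to(R,W)$ locally uniformly, and $G_n\to G$ at the continuity points of $G$.

Then $dG_n\to dG$ vaguely, with locally bounded variation. Proposition 1 therefore passes to the limit and gives (2). Applying (22) at $t=t_0+\gamma_ny$ shows that $\mathbb P\{|R(y)|>CL^2\}\lesssim1/L$, uniformly in $y$. So every limit is a solution. In particular, a solution exists.

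*Step 5: uniqueness.* Given two solutions, couple them so that they have the same $W$ and are conditionally independent given $W$, as in Yamada and Watanabe (1971). Put
$$V=(R_1-R_2)^\top\Sigma^{-1}(R_1-R_2).$$
By (2), $V$ is locally Lipschitz with $V'=-2(R_1-R_2)^\top(G_1-G_2)$, and
$$\tfrac12\,dV'=(G_1-G_2)^\top\Sigma\,(G_1-G_2)\,dy+R_1^\top dG_2+R_2^\top dG_1 .$$
All three terms are non-negative, so $V$ is convex.

A non-constant convex function tends to infinity in at least one direction. Since $\{V(y)\}$ is bounded in probability, $V$ is almost surely constant. The first term then vanishes, and $G_1=G_2$. Thus the law of $G$ is unique.

*Step 6: properties of the limit.* For every $h$, the triple
$$\big(G(y+h)-\beta(t_0)h,\ R(y+h),\ W(y+h)-W(h)\big)$$
is again a solution. This gives stationarity. Each path of $G$ has only countably many jumps, so $G$ is almost surely continuous at any fixed point. Together with Steps 4 and 5, this proves Theorem 1.

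The right-continuous version of $(-G(-y),R(-y),W(-y))$ is also a solution, which gives symmetry.

Suppose that $c^\top G(0)$ is degenerate. By symmetry and stationarity, $c^\top\{G(y)-\beta(t_0)y\}\equiv0$. Then (2) gives $c^\top\Sigma^{-1}\{R(y)-R(0)\}=c^\top\Sigma^{-1}W(y)$. This is bounded in probability only if $c=0$.

Finally, let $c^\top\beta(t_0)\ne0$, and consider a level set of $y\mapsto c^\top\{G(y)-\beta(t_0)y\}$. At almost every point $y$ of this set, $G'(y)\in K\setminus\{0\}$ and $R(y)^\top G'(y)=0$. Hence $b_k^\top R(y)=0$ for some generator $b_k$. Since $b_k^\top R\ge0$ and $R-W$ is locally Lipschitz,
$$\liminf_{h\downarrow0}\,h^{-1}b_k^\top\{W(y+h)-W(y)\}>-\infty .$$
For fixed $y$ this event has probability zero. By Fubini's theorem the level set is almost surely a null set, and stationarity shows that $c^\top G(0)$ has no atoms. ∎

### S9 Proof of Corollary 1

Let $p=0$. By (2), the convex function $\Sigma\int_0^yG-R(0)$ lies below $W(y)+\Sigma\beta(t_0)y^2/2$ and touches it on the support of $dG$. By stationarity this support is unbounded in both directions, so the function is the greatest convex minorant. The switching relation and Brownian scaling (Groeneboom and Wellner, 1992) give
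$$G(0)\overset d=\{4\beta(t_0)/\Sigma\}^{1/3}\,\mathbb Z .$$

If $F(1)<1$, then (A) holds with $\beta=f/S$, and $\Sigma=\frac23S(t_0)^2g(t_0,t_0)/f(t_0)$. By the delta method the limit for $\hat F$ is $\{6f(t_0)^2/g(t_0,t_0)\}^{1/3}\mathbb Z$, as claimed.

If $F(1)=1$, we run the proof with $(B,\beta,q)$ replaced by $(F,f,z\mapsto1/z)$. Put $U_{J+1}=1$ and $\hat F(1)=1$. Let $\sum$ run over all $J+1$ intervals of each subject, with $\delta=1(u<T^*\le v)$. The changes are as follows.

1. *Optimality.* The log-likelihood is $\sum\delta\log z$. Perturbing $\hat F$ towards a point mass, or away from one of its atoms, gives Proposition 1 with the same formula for $\hat R$.
2. *Information.* Now $\kappa=g/z$ and $\kappa_0=g_0/F$. The measure $\mu$ gains the segment $\{v=1\}$, with kernel $g_1/(1-F)$, where $g_1$ is the density of $U_J$. This density is Lipschitz, since it equals the examination intensity minus $\int_u^1g(u,v)\,dv$. As $D(1)=0$, the new segment is treated exactly like $\{u=0\}$. The cell $\{1\}$ replaces the last cell, and no truncation at $\tau_n$ is needed.
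3. *Global bounds.* In S2 and S4 replace the weight $u$ by $w(u)=u(1-u)$, and bracket the candidate distribution functions directly. Lemma 1 becomes $\sup|D|\lesssim\bar\epsilon^{\,2/3}$ and $\int_{n^{-1/5}}^{1-n^{-1/5}}D^2/w\lesssim\bar\epsilon^{\,2}$. Let $D^\circ$ and the functions in $V_j$ vanish at both ends. Prove (12) by applying Cauchy–Schwarz from both ends, and replace $\underline u$ by the minimum of $w$ over the dyadic interval.
4. *Noise.* Within a subject, the terms $\delta_i/z_i-1$ have covariances $1(i=j)/z_i-1$. The constant $-1$ cancels in increments of $W_r$ near $t_0$ if the two intervals adjacent to an examination are both retained. In any case it changes the covariance over a window of length $O(\gamma_n)$ by only $O(\gamma_n/n)=o(a_n\gamma_n/n)$. So Step 1 of S8 is unaffected.

All other steps are unchanged. We obtain Theorem 1 for $\hat F$, with slope $f(t_0)$ and $\Sigma=\frac23g(t_0,t_0)/f(t_0)$. This gives the same constant. ∎
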